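\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Nm}{Nm}

\title{Successive Minima of Rings of Integers in Degree at Most Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
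The successive minima of the ring of integers of a degree $d$ number field are the arithmetic counterpart of the Tschirnhausen bundle of a cover of $\PP^1$. We determine, up to bounded factors, which successive minima occur when $d\le 6$. For fields with Galois group $S_d$, the only constraints are the inequalities $\lambda_{i+j}\ll\lambda_i\lambda_j$ of Bhargava and Lenstra. In every degree, we realize a full-dimensional part of the region allowed by these inequalities.

The difficulty is to produce \emph{maximal} orders. We specialize a few fixed covers of $\PP^1$ at rational points which meet the branch points with prescribed multiplicities. This reduces maximality to a squarefree sieve for binomial forms with very large coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field of degree $d$ and absolute discriminant $\Delta_K$. The norm $|x|^2=\frac1d\sum_{\sigma\colon K\to\CC}|\sigma(x)|^2$ makes $\cO_K$ a lattice, with successive minima $1=\lambda_0\le\lambda_1\le\dots\le\lambda_{d-1}$. Put $e_i(K)=\log\lambda_i$ and $\be(K)=(e_1(K),\dots,e_{d-1}(K))$. Minkowski's second theorem gives
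\begin{equation}\label{eq:mink}
\textstyle\sum_i e_i(K)=\frac12\log\Delta_K+O(1).
\end{equation}
The $e_i(K)$ play the role of the scrollar invariants of a smooth cover $C\to\PP^1$, so the Tschirnhausen realization problem has the following arithmetic form.

\begin{question}[Arithmetic realization problem]\label{q:main}
Which tuples in $\RR^{d-1}$ are, up to a bounded error, equal to $\be(K)$ for a number field $K$ of degree $d$?
\end{question}

Define the cone
\[
P_d=\{\be\in\RR^{d-1} : 0\le e_1\le\dots\le e_{d-1},\ \ e_{i+j}\le e_i+e_j\},
\]
and let $\mathcal P_d$ be its slice $\sum e_i=1$. Bhargava and Lenstra proved that $\lambda_{i+j}\le\sqrt d\,\lambda_i\lambda_j$ if $K$ is \emph{primitive}, that is, has no subfields other than $\QQ$ and $K$ \cite[Theorem~1.1]{V1}. For such fields $\be(K)$ is within $O(1)$ of $P_d$.

If one allows arbitrary orders in place of $\cO_K$, much is known. Extending work of Chiche-lapierre for $d=3,4$, Vemulapalli showed that the normalized minima of orders in $S_d$-fields accumulate at every point of $\mathcal P_d$ \cite[Theorem~1.13]{V1}. She also counted orders with given minima for $d\le5$, and sieved to maximal orders for $d=3$ \cite{V2}.

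Maximal orders correspond to smooth curves. Over $\CC$, Vemulapalli conjectured that the scrollar invariants of smooth primitive covers are the nonzero integer points of $P_d$ \cite[Conjecture~1.3]{VV}. Vakil and Vemulapalli proved this for $d=4$, and realized a full-dimensional part of $P_d$ in every degree \cite{VV}. Frengley and Vemulapalli proved it for $d=5$, and proposed extending their work to number fields \cite[Theorem~1.4 and Section~7.2]{FV1}. They later classified the scrollar invariants of sextic covers, by constructing imprimitive ones; the primitive sextic case is left open there \cite{FV2}.

We answer Question~\ref{q:main} for all $d\le6$, both for primitive fields and for arbitrary fields. The main cases are $d=5$ and $d=6$.

\begin{theorem}\label{thm:main}
Let $3\le d\le6$. There is a constant $M$ such that for every $\be\in P_d$ there is a degree $d$ number field $K$ with Galois group $S_d$ and
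\[
|e_i(K)-e_i|\le M\qquad(1\le i\le d-1).
\]
There are at least $M^{-1}\exp(\frac1{20}\sum_i e_i)$ such fields.
\end{theorem}

This settles the question in degrees $3$ and $5$. In degree $6$ we need two more cones. Both are defined by $0\le e_1\le\dots\le e_5$, $e_5\le e_1+e_4$ and $e_5\le e_2+e_3$, together with
\begin{align*}
D_3:&\quad e_2\le 2e_1,\quad e_4\le e_1+e_3;\\
D_2:&\quad e_3\le e_1+e_2,\quad e_4\le 2e_2,\quad e_1+e_4+e_5\le 2e_2+2e_3.
\end{align*}

\begin{theorem}\label{thm:all}
As $K$ ranges over all sextic fields, the set of points $\be(K)$ is at bounded Hausdorff distance from $D_2\cup D_3$. For quartic fields, the same holds with the cone $\{0\le e_1\le e_2\le e_3\le e_1+e_2\}$.
\end{theorem}

The last inequality defining $D_2$ was discovered, for smooth curves, in \cite{FV2}. Our construction also gives an arithmetic version of the full-dimensionality result of \cite{VV}.

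\begin{theorem}\label{thm:open}
For every $d\ge3$ there is a nonempty open cone in $\RR^{d-1}$, contained in $P_d$, each of whose points is within $O(1)$ of $\be(K)$ for a degree $d$ field $K$ with Galois group $S_d$.
\end{theorem}

Following \cite{V1}, but with the normalization of \cite{VV}, define the \emph{spectrum} of a family of fields or orders to be the set of limit points of $\be/(\frac12\log\Delta)$. For $d\le6$, the spectrum of all orders is the one conjectured by Lenstra \cite[Theorem~1.16]{V1}. It is obtained from the cones above by deleting the last inequality of $D_2$. The point $(1,3,3,6,6)$ shows that this deletion enlarges $D_2\cup D_3$. Letting $\be$ tend to infinity along rays in Theorems~\ref{thm:main} and~\ref{thm:all} therefore gives the following.

\begin{coro}
For $3\le d\le6$, the spectrum of rings of integers of $S_d$-fields is $\mathcal P_d$. The spectrum of all rings of integers of degree $d$ equals that of all orders when $d\le5$, and is strictly smaller when $d=6$.
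\end{coro}

\subsection{Proof overview}
In Section~\ref{sec:nec} we show that the inequalities in Theorem~\ref{thm:all} are necessary. The rest of the paper constructs fields.

We use no parametrization of rings. Our model is the pure field $\QQ(\sqrt[d]{u_1u_2^2u_3^3\cdots})$, whose minima are read off from the sizes of the $u_r$. In Section~\ref{sec:spec} we replace the Kummer cover by any cover with rational branch points, and take its fiber over $\pm\prod u_r^r/\prod v_r^r$. The logarithmic minima of the fiber are explicit linear functions of the $\log u_r$ and $\log v_r$, provided that one binomial for each further branch point is nearly squarefree. The outcome is Theorem~\ref{thm:spec}.

The required sieve is in Section~\ref{sec:sieve}. It follows the methods of Prachar \cite{Pr} and Greaves \cite{Gr}. The point is to make it uniform when the coefficients and the modulus are powers of the range of the variables.

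In Section~\ref{sec:deduce} we deduce Theorems~\ref{thm:main} and~\ref{thm:open}. One Belyi map reaches all of $P_5$. For $P_6$ we need a trinomial and one cover of genus $1$. Section~\ref{sec:imprim} constructs the imprimitive fields.

\subsection{Conventions}
Implied constants depend only on $d$ and on the fixed covers under discussion. We put $e_0=0$ and $\delta_i=e_i-e_{i-1}$. For $\sigma\in S_d$, the index $\ind\sigma$ is $d$ minus the number of cycles of $\sigma$. We write $\one_I$ for the indicator vector of $I\subseteq\{1,\dots,d-1\}$.

\section{The necessity of the inequalities in Theorem~\ref{thm:all}}\label{sec:nec}

A point which satisfies the inequalities of a polyhedral cone up to $O(1)$ lies within $O(1)$ of that cone. By \cite[Theorem~1.9]{V1}, every quartic field has $e_3\le e_1+e_2+O(1)$. By the same theorem, every sextic field satisfies, up to $O(1)$, either all the inequalities of $D_3$ or all but the last of those of $D_2$. We supply the missing inequality by adapting the argument of \cite[Section~2]{FV2}.

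\begin{proposition}\label{prop:nec}
If $K$ is a sextic field, then $\be(K)$ is within $O(1)$ of $D_2\cup D_3$.
\end{proposition}

\begin{proof}
Write $e_i=e_i(K)$. We may assume that all but the last inequality of $D_2$ hold up to $O(1)$. Suppose first that $\lambda_4\le\sqrt6\lambda_1\lambda_3$. If $e_2\le2e_1$, then $\be(K)$ is within $O(1)$ of $D_3$. If $e_2>2e_1$, then
\[
e_1+e_4+e_5\le 2e_1+e_2+2e_3+O(1)\le 2e_2+2e_3+O(1).
\]

Now suppose that $\lambda_4>\sqrt6\lambda_1\lambda_3$. Let $1,v_1,\dots,v_5$ be independent vectors realizing the minima, and let $M$ be the $\QQ$-span of $1,v_1,v_2,v_3$. Since $|xy|\le\sqrt6|x||y|$, we have $v_1M\subseteq M$. So the degree of $E=\QQ(v_1)$ divides $4$ and $6$, and $E$ is quadratic.

The quotients $L_1=(M\cap\cO_K)/\cO_E$ and $L_2=\cO_K/(M\cap\cO_K)$ are invertible $\cO_E$-modules, and we give them the quotient metrics. The covolumes of $\cO_E$, $L_1$, $L_2$ are comparable to $\lambda_1$, $\lambda_2\lambda_3$, $\lambda_4\lambda_5$. Their Arakelov degrees are therefore
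\[
\deg L_1=e_1-e_2-e_3+O(1),\qquad \deg L_2=e_1-e_4-e_5+O(1).
\]
Multiplication induces a map $L_1^{\otimes2}\to L_2$ of bounded norm at each infinite place. It is nonzero, because $K$ has no quartic subfield. Hence $2\deg L_1\le\deg L_2+O(1)$, which is the last inequality of $D_2$.
\end{proof}

\section{Successive minima of specializations}\label{sec:spec}

We will always compute $\be(K)$ by the following criterion.

\begin{lemma}\label{lem:crit}
Let $1,\omega_1,\dots,\omega_{d-1}\in\cO_K$ be linearly independent, and let $\be\in\RR^{d-1}$. Suppose that $\log|\omega_i|\le e_i+O(1)$ for all $i$, and that $\log\Delta_K\ge2\sum e_i-O(1)$. Then $\be(K)$ is within $O(1)$ of the increasing rearrangement of $\be$.
\end{lemma}

\begin{proof}
After rearranging, $e_i(K)\le e_i+O(1)$ for every $i$. By \eqref{eq:mink}, also $\sum e_i(K)\ge\sum e_i-O(1)$.
\end{proof}

\subsection{Frames and the specialization theorem}
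Fix a smooth, geometrically irreducible cover $t\colon C\to\PP^1$ of degree $d\ge3$ over $\QQ$. We assume that its branch points are $0$, $\infty$ and $\tau_1,\dots,\tau_s\in\QQ^\times$, with $s\ge1$. Let $\sigma_\tau\in S_d$ be the local monodromy at $\tau$. We also assume:
\begin{equation}\label{eq:gen}
\text{no proper subgroup of $S_d$ contains a conjugate of every $\sigma_\tau$.}
\end{equation}

\begin{defn}
A \emph{frame} is a basis $z_0=1,z_1,\dots,z_{d-1}$ of $\QQ(C)$ over $\QQ(t)$, regular away from the fibers over $0$ and $\infty$, together with rational numbers $\alpha_i,\beta_i$ (where $\alpha_0=\beta_0=0$) such that:
\begin{enumerate}[label=(F\arabic*)]
\item $z_i=O(|t|^{\alpha_i})$ as $t\to\infty$, and $z_i=O(|t|^{\beta_i})$ as $t\to0$;
\item the eigenvalues of the permutation matrices $\sigma_\infty$ and $\sigma_0$, with multiplicity, are the numbers $\exp(2\pi\sqrt{-1}\alpha_i)$ and $\exp(2\pi\sqrt{-1}\beta_i)$ respectively;
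\item $2\sum_i(\alpha_i-\beta_i)=\sum_j\ind\sigma_{\tau_j}$.
\end{enumerate}
A \emph{drop} at $\tau\in\{\tau_1,\dots,\tau_s\}$ is a set $I\subseteq\{1,\dots,d-1\}$ with $2|I|=2\ind\sigma_\tau-\ind\sigma_\tau^2$, such that for each $i\in I$ some function $y_i\in z_i+\sum_{j\notin I}\QQ z_j$ is $O(|t-\tau|^{1/2})$ as $t\to\tau$. Here and below, $j\notin I$ includes $j=0$.
\end{defn}

Given a frame, define vectors in $\ZZ^{d-1}$ by
\[
U_r=(\lceil r\alpha_1\rceil,\dots,\lceil r\alpha_{d-1}\rceil),\qquad V_r=(\lfloor r\beta_1\rfloor,\dots,\lfloor r\beta_{d-1}\rfloor).
\]

\begin{defn}
Fix a frame and a drop $I$. A \emph{recipe} is a list of real numbers $a_r,b_r\ge0$ $(1\le r\le d)$ and $c\ge0$ with $\sum ra_r=\sum rb_r$. Its \emph{height}, \emph{levels} and \emph{value} are
\[
n=\sum_r rb_r,\qquad \ell_r=a_r+b_r-2c,\qquad \be=\sum_r b_rU_r-\sum_r a_rV_r-c\one_I .
\]
\end{defn}

\begin{theorem}\label{thm:spec}
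Consider a recipe which satisfies one of the following conditions:
\begin{enumerate}[label=(\Alph*)]
\item $n\le3\ell_1$ and $2c\le a_1$;
\item $2c\le n$, and $n\le2.99\,\ell_k$ for some $k\in\{1,2,4\}$ with $k\le d$ and $\sigma_\infty^k\ne1$.
\end{enumerate}
If $c>0$, assume also that its value satisfies $e_i\ge e_j$ for all $i\in I$ and $j\notin I$. Then there are $\gg\exp(3n/10)$ degree $d$ fields $K$ with Galois group $S_d$ for which $\be(K)$ is within $O(1)$ of the increasing rearrangement of $\be$. The constants do not depend on the recipe.
\end{theorem}

The proof has two inputs. The first is the specialization inertia theorem. We say that $t_0\in\QQ$ meets $\tau$ at $p$ with multiplicity $r\ge1$ if $v_p(t_0-\tau)=r$, or if $\tau=\infty$ and $v_p(t_0)=-r$.

\begin{theorem}[{Beckmann \cite[Proposition~4.2]{Be}; see \cite[Section~2.2.3]{Le}}]\label{thm:beck}
There is a finite set $S$ of primes, depending only on the cover, with the following property. Suppose that $t_0\in\QQ$ is not a branch point, and meets a branch point $\tau$ at $p\notin S$ with multiplicity $r$. Then the inertia group at $p$ acts on the fiber over $t_0$ through the group generated by a conjugate of $\sigma_\tau^r$.
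\end{theorem}

The second input is a sieve, which we prove in Section~\ref{sec:sieve}. Write $\tau_j=n_j/m_j$ in lowest terms. Given $q_0$, call an integer \emph{almost squarefree} if it is divisible by no prime power $p^r>q_0$ with $r\ge2$.

\begin{proposition}\label{prop:sieve}
Let $k\in\{1,2,4\}$. There is a constant $q_0$ such that the following holds for all sufficiently large $H$, with implied constants independent of $H$.

Let $A,B$ be coprime positive integers. Suppose that $AB$ has at most $2d$ distinct prime factors, all larger than $H$, and that if $k>1$ then one of them divides $AB$ exactly once. Let $X,Y,W\ge H$ be real numbers with $AX^k=BY^k=N$, and put $L=XY/W^2$. Suppose that either
\begin{enumerate}[label=(\Alph*)]
\item $k=1$, $N\le L^3$ and $X\ge HW^2$; or
\item $N\le L^{2.99}$ and $N\ge HW^2$.
\end{enumerate}
Then there are a prime $w\in[W,2W]$ not dividing $AB$, a sign $\epsilon$, and $\gg L$ pairs of coprime positive integers $x\asymp X$, $y\asymp Y$ with the following properties. The numbers
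\[
F_j(x,y)=\epsilon m_jAx^k-n_jBy^k
\]
satisfy $|F_j|\asymp N$ and $w^2\mid F_1$, and each of
\begin{equation}\label{eq:forms}
x,\quad y,\quad F_1/w^2,\quad F_2,\quad\dots,\quad F_s
\end{equation}
is almost squarefree and prime to $ABw$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:spec}}
Number the branch points so that $I$ is a drop at $\tau_1$, and put $k=1$ in case (A). After multiplying the $z_i$ $(i\ge1)$ by integers, we may assume that their characteristic polynomials have coefficients in $\ZZ[t^{\pm1}]$. Enlarge $S$ to contain the primes dividing $d!\prod m_jn_j$, and those in the denominators of the coefficients of the $y_i$ and of their characteristic polynomials. Fix a large constant $H>\max S$.

\smallskip\noindent\emph{The point.}
For $r\ne k$ choose primes $u_r,v_r>H$, all distinct, with $\log u_r=a_r+O(1)$ and $\log v_r=b_r+O(1)$. For a second constant $H'$, put
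\[
A=\prod_{r\ne k}u_r^r,\qquad B=\prod_{r\ne k}v_r^r,\qquad W=H\exp(c),\qquad N=H'\exp(n).
\]
Then $X\asymp H'^{1/k}\exp(a_k)$, $Y\asymp H'^{1/k}\exp(b_k)$ and $L\asymp H'^{2/k}\exp(\ell_k)$, with constants independent of $H'$. So Proposition~\ref{prop:sieve} applies once $H'$ is large enough. For each pair $(x,y)$ that it provides, set
\[
u_k=x,\qquad v_k=y,\qquad t_0=\epsilon\prod_ru_r^r\Big/\prod_rv_r^r .
\]
Then $|t_0|\asymp1$ and $t_0-\tau_j=F_j/(m_jBy^k)$. Let $K$ be the algebra of functions on the fiber over $t_0$. Distinct pairs give distinct $t_0$. After discarding $O(1)$ pairs, we may therefore assume that the restrictions $z_i(t_0)$ form a basis of $K$.

\smallskip\noindent\emph{The Galois group.}
The integers \eqref{eq:forms} are almost squarefree and have size $\gg H$. Since $H$ is large, each is divisible exactly once by some prime outside $S$. The same is true of $u_1$ and $v_1$. So $t_0$ meets every branch point with multiplicity one at some prime outside $S$. By Theorem~\ref{thm:beck} and \eqref{eq:gen}, $K$ is a field with Galois group $S_d$.

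\smallskip\noindent\emph{The discriminant.}
If $t_0$ meets $\tau$ at $p\notin S$ with multiplicity $r$, then $p$ is tame and $v_p(\Delta_K)=\ind\sigma_\tau^r$. Each integer in \eqref{eq:forms} is, up to a bounded factor, the product of the primes outside $S$ which divide it exactly once. Hence $\log\Delta_K$ is at least
\begin{equation}\label{eq:disc}
\sum_ra_r\ind\sigma_0^r+\sum_rb_r\ind\sigma_\infty^r+n\sum_j\ind\sigma_{\tau_j}-c\,(2\ind\sigma_{\tau_1}-\ind\sigma_{\tau_1}^2),
\end{equation}
up to $O(1)$. The eigenvalues of an $m$-cycle have exponents $0,\frac1m,\dots,\frac{m-1}m$, with sum $\frac{m-1}2$. So (F2) gives
\[
2\sum_i(\lceil r\alpha_i\rceil-r\alpha_i)=\ind\sigma_\infty^r,\qquad 2\sum_i(r\beta_i-\lfloor r\beta_i\rfloor)=\ind\sigma_0^r .
\]
Together with (F3) and the definition of a drop, this shows that \eqref{eq:disc} equals $2\sum e_i$.

\smallskip\noindent\emph{Short integers.}
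Put $\rho_i=\prod_rv_r^{\lceil r\alpha_i\rceil}u_r^{-\lfloor r\beta_i\rfloor}$ and $\omega_i=\rho_iz_i(t_0)$. By (F1), the $j$-th coefficient of the characteristic polynomial of $z_i$ involves only powers $t^m$ with $j\beta_i\le m\le j\alpha_i$. For such $m$ we have $\rho_i^jt_0^m\in\ZZ$, so $\omega_i\in\cO_K$. Also $|\omega_i|\ll\rho_i$, because $|t_0|\asymp1$. Thus $\log|\omega_i|\le e_i+O(1)$ unless $c>0$ and $i\in I$.

In that case, the $j$-th coefficient of the characteristic polynomial of $y_i$ is divisible by $(t-\tau_1)^{\lceil j/2\rceil}$. Since $w^2\mid F_1$, the element $y_i(t_0)/w$ is integral at $w$. Now $\rho_iy_i(t_0)$ is $\omega_i$ plus a combination of the $\omega_j$, $j\notin I$, with $w$-integral rational coefficients. Reducing these modulo $w$ gives integers $0\le h_{ij}<w$ with
\[
\omega_i'=\frac1w\Big(\omega_i+\sum_{j\notin I}h_{ij}\omega_j\Big)\in\cO_K .
\]
Since $e_j\le e_i$ for $j\notin I$, we have $\log|\omega_i'|\le e_i+O(1)$. Lemma~\ref{lem:crit} now gives the assertion about $\be(K)$.

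\smallskip\noindent\emph{The number of fields.}
We have $\Delta_K\le N^{O(1)}$. Since $\sigma_\infty^k\ne1$, each of $y$ and $F_1/w^2$ is a bounded integer times a divisor of $\Delta_K$. These two numbers determine $(x,y)$. By the divisor bound, each field arises from $O(N^{1/30})$ pairs. As $L\ge N^{1/3}$, we obtain $\gg N^{3/10}$ fields. \qed

\section{The sieve and the proof of Proposition~\ref{prop:sieve}}\label{sec:sieve}

We use the following theorem of Bombieri, Granville and Pintz \cite{BGP}: any $P$ consecutive terms of a nonconstant arithmetic progression of integers contain $O_\varepsilon(P^{2/3+\varepsilon})$ squares, uniformly in the progression. The bound $O(P^{3/4})$ will suffice.

Give $\RR^2$ the norm $\|(x,y)\|=\max(|x|/X,|y|/Y)$. We will choose three large constants, in the order $\kappa$, $q_0$, $H$. Note that $L\ge N^{1/3}\ge H^{1/3}$. If $k>1$, then each $F_j$ is irreducible, by Eisenstein's criterion.

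\subsection{Choosing the prime $w$}
There are $\gg W/\log W$ primes $w\equiv3\pmod4$ in $[W,2W]$ which do not divide $AB$. Modulo $w^2$, every unit is $\pm$ a fourth power. So for each $w$ we may choose $\epsilon$ and a unit $\theta$ with $F_1(\theta,1)\equiv0\pmod{w^2}$. Put
\[
\Gamma=\{(x,y)\in\ZZ^2 : x\equiv\theta y \bmod w^2\}.
\]
We claim that for some $w$, every nonzero vector of $\Gamma$ has norm greater than $\kappa/L$.

Suppose that $(x,y)\in\Gamma$ is nonzero and has norm at most $\kappa/L$. Then $|x|\le\kappa W^2/Y$ and $|y|\le\kappa W^2/X$. Both bounds are less than $w^2$, so $xy\ne0$. In case (A) this is impossible, because $\kappa W^2/X<1$.

In case (B) we have $F_1(x,y)\ne0$. For $k>1$ this follows from irreducibility. For $k=1$, the equation $F_1=0$ would give $B\mid x$, and then $N=BY\le\kappa W^2$. Therefore
\[
W^2\le|F_1(x,y)|\ll\kappa N/L\le\kappa L^{1.99},
\]
and so $L\gg_\kappa W^{1.005}$. There are at most $4\kappa^2W^2/L$ possible vectors $(x,y)$. Each accounts for $O(\log L)$ primes $w$, since $w$ must divide the nonzero integer $F_1(x,y)$ for one of the two signs. So only $O_\kappa(W^{0.996})$ primes fail, and the claim follows.

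Fix such a $w$. The successive minima of $\Gamma$ satisfy $\mu_1\mu_2\asymp1/L$, so $\mu_2\ll1/\kappa$. Put $\eta=\frac18\min(1,|\tau_1|,\dots,|\tau_s|)$. On the rectangle $[\eta X,2\eta X]\times[Y/2,Y]$ we have $|F_j|\asymp N$ for all $j$.

We count the primitive vectors of $\Gamma$ in this rectangle by M\"obius inversion, omitting the line through a shortest vector. Only the lattices $m\Gamma$ with $m\le1/\mu_2$ contribute, and each gives an error $O(1/(m\mu_1))$. The count is therefore
\[
\frac{3\eta XY}{\pi^2w^2}+O\big(L\mu_2\log(2/\mu_2)\big),
\]
which is $\gg L$ for large $\kappa$. We show that most of these vectors have the required properties.

\subsection{Small primes}
A sublattice of index $q$ in $\Gamma$ contains
\begin{equation}\label{eq:lat}
O(1+L/q)
\end{equation}
primitive vectors of $\Gamma$ of norm at most $1$. Indeed, either its vectors of norm at most $1$ lie on a line, or they span the plane and number $O(L/q)$.

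Discard the vectors for which a prime dividing $ABw$ divides $xy$, and then those with $w^3\mid F_1$. They lie in $O(1)$ sublattices of index at least $H$ (for the last condition, use Hensel's lemma). So we lose $O(1+L/H)$ vectors. For the remaining ones, $x$ and $y$ are coprime. The integers \eqref{eq:forms} are prime to $ABw$, since the $\tau_j$ are distinct modulo $w$.

Let $G$ be one of the forms \eqref{eq:forms}, and let $m$ be prime to $ABw$. Each zero of $G$ in $\PP^1(\ZZ/m)$ determines a sublattice $\Gamma'$ of index $m$ in $\Gamma$, on which $G/m$ is an integral form. These sublattices contain all remaining vectors with $m\mid G$. Let $\varrho(m)$ be their number. If $G$ is linear, then $\varrho(m)=1$. In general $\varrho(p^r)=O(1)$, because the part of the discriminant of $F_j$ prime to $AB$ is bounded. Hence $\varrho(m)\ll_\varepsilon m^\varepsilon$.

Put $Q=L\sqrt{\log L}$. For each prime $p\le Q$, discard the vectors for which $G$ is divisible by the least power $p^r>q_0$ with $r\ge2$. By \eqref{eq:lat}, the number discarded is
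\[
\ll Lq_0^{-1/2}+\pi(Q)\ll Lq_0^{-1/2}+L/\sqrt{\log L}.
\]

\subsection{Large primes}
It remains to count the vectors with $G=\pm mp^2$ for a prime $p>Q$. Here $m$ is prime to $ABw$, and $m\le M$ for some $M\ll N/Q^2$.

Fix $m$ and one of the lattices $\Gamma'$. Let $\mathbf v_1,\mathbf v_2$ be a reduced basis of $\Gamma'$, and put $T_i=1/\|\mathbf v_i\|$. Then $T_1\ge T_2$ and $T_1T_2\asymp L/m$. Our vectors have the form $h_1\mathbf v_1+h_2\mathbf v_2$ with $h_i\ll T_i$, and at most two of them have $h_2=0$. Fix $h_2\ne0$, and put
\[
g(h_1)=\pm G(h_1\mathbf v_1+h_2\mathbf v_2)/m\in\ZZ[h_1].
\]
We claim that $O(T_1^{3/4})$ values of $h_1$ occur. There are three cases.
\begin{enumerate}[label=(\roman*)]
\item If $G$ is linear and $g$ is nonconstant, this follows from \cite{BGP}.
\item Suppose that $G$ is linear and $g$ is constant. The map $G\colon\Gamma\to\ZZ$ is onto, so $G/m\colon\Gamma'\to\ZZ$ is onto and $g=\pm h_2$. But $h_2\ll T_2\ll\sqrt L$, so $g$ cannot equal $p^2$ with $p>Q$.
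\item Suppose that $G$ is not linear. Then we are in case (B), so $M\ll L^{0.99}$ and $T_1\gg L^{0.005}$. The polynomial $g$ is separable of degree $k$, with coefficients of size $L^{O(1)}$. By Weil's bound, for all but $O(\log L)$ primes $l$ it takes nonsquare values on at least a third of the classes modulo $l$. The large sieve with the primes $l\le\sqrt{T_1}$ leaves $O(\sqrt{T_1}\log T_1)$ values of $h_1$.
\end{enumerate}
Since $T_2T_1^{3/4}\le(T_1T_2)^{7/8}$, the total number of vectors is
\[
\ll\sum_{m\le M}\varrho(m)\big(1+(L/m)^{7/8}\big)\ll\big(M+L^{7/8}M^{1/8}\big)\max_{m\le M}\varrho(m).
\]
If $G$ is linear, then $\varrho=1$ and $M\ll L/\log L$. Otherwise $M\ll L^{0.99}$. In both cases the total is $O(L(\log L)^{-1/8})$.

Choosing $q_0$ and then $H$ large, we have discarded less than half of the vectors. This proves Proposition~\ref{prop:sieve}. \qed

\section{Deducing Theorems~\ref{thm:main} and~\ref{thm:open} from Theorem~\ref{thm:spec}}\label{sec:deduce}

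Recipes for the same frame and drop can be added, and multiplied by nonnegative scalars. The height, levels and value are linear in the recipe, and condition (A) is preserved by these operations. We write a recipe as the formal sum giving its value. We also abbreviate vectors by strings of digits, so that $1223$ means $(1,2,2,3)$.

The covers used for Theorem~\ref{thm:main} have total ramification $\sum_\tau\ind\sigma_\tau\le12$. Since \eqref{eq:disc} equals $2\sum e_i$, all our recipes have $\sum e_i\le6n$. The count in Theorem~\ref{thm:main} will therefore follow from the count in Theorem~\ref{thm:spec}.

\begin{lemma}\label{lem:gens}
For $d\le6$, the cone $P_d$ is generated by its points with $e_1=1$ and all $\delta_i\in\{0,1\}$.
\end{lemma}

\begin{proof}
A nonzero point may be scaled so that $e_1=1$. Omitting conditions which involve an index at least $d$, the inequalities of $P_d$ become
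\[
0\le\delta_i\le1,\qquad\delta_3\le\delta_2+1-\delta_4,\qquad\delta_5\le\delta_2+1-\delta_4 .
\]
For $i\ne4$, let $\chi_i$ be the indicator function of $[0,\delta_i)$ in $\RR/\ZZ$. Let $1-\chi_4$ be the indicator function of $[\delta_2,\delta_2+1-\delta_4)$. If $\chi_2(u)=0$ and either $\chi_3(u)=1$ or $\chi_5(u)=1$, then $\chi_4(u)=0$. So for every $u$ the numbers $\chi_i(u)$ satisfy the same inequalities. Their averages over $u$ are the $\delta_i$.
\end{proof}

\subsection{Trinomials}
Consider the cover $t=\xi^{d-1}(\xi-1)$. Its monodromy is a $d$-cycle at $\infty$, a $(d-1)$-cycle at $0$, and a transposition at the image $\tau$ of $\xi_0=(d-1)/d$. A doubly transitive group containing a transposition is $S_d$, so \eqref{eq:gen} holds. A frame is given by
\[
z_i=\xi^{i-1}(\xi-1),\qquad\alpha_i=\frac id,\qquad\beta_i=\frac{i-1}{d-1}\qquad(1\le i\le d-1).
\]
The monic polynomial $(t-\tau)/(\xi-\xi_0)$ shows that $\{d-1\}$ is a drop at $\tau$. Put $\nu=\one_{\{d-1\}}$. Here $V_1=0$, and we omit it from recipes; the number $a_1$ is determined by $\sum ra_r=\sum rb_r$. With this convention, each recipe $U_r$ satisfies (A), and so does $U_r-\nu$ for $r\ge3$.

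For $d=3$, the generators in Lemma~\ref{lem:gens} are $11=U_1$ and $12=U_2$. For $d=4$, they are $111=U_1$, $112=U_2$, $123=U_4$ and $122=U_4-\nu$. This proves Theorem~\ref{thm:main} for $d\le4$.

\begin{proof}[Proof of Theorem~\ref{thm:open}]
The values of the recipes with $c=0$ which satisfy (A) form a convex cone. It contains every $U_r$, and contains $U_1-\varepsilon V_r$ for small $\varepsilon>0$. If it has interior points, then so does its image under increasing rearrangement, and that image lies in $P_d$ by Theorem~\ref{thm:spec} and the Bhargava--Lenstra inequalities. So it suffices to show that the $U_r$ and $V_r$ span $\RR^{d-1}$.

Suppose that $(g_1,\dots,g_{m-1})$ is orthogonal to the vectors $(\lfloor rj/m\rfloor)_j$ for $1\le r\le m$, or to the corresponding vectors of ceilings. Then it is orthogonal to the vectors of fractional parts $(\{rj/m\})_j$ for all $r\in\ZZ$. Put $\psi(x)=\frac12(\{x\}-\{-x\})$. Davenport's identity $\sum_{h\ge1}\mu(h)\psi(hx)/h=-\sin(2\pi x)/\pi$, valid for all real $x$ \cite{Da}, shows that $g$ is orthogonal to every $(\sin(2\pi rj/m))_j$. Hence $g_j=g_{m-j}$.

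Now let $g\in\RR^{d-1}$ be orthogonal to all the $U_r$ and $V_r$. Taking $m=d$ and $m=d-1$ gives $g_j=g_{d-j}=g_{j+1}$ for $1\le j\le d-2$. So $g$ is constant, and orthogonality to $U_1$ gives $g=0$.
\end{proof}

\subsection{Degree five}
We use the cover $t=\xi^3(\xi-1)^2$. Its monodromy is a $5$-cycle at $\infty$, has type $(3,2)$ at $0$, and is a transposition at the image of $\xi=3/5$. So \eqref{eq:gen} holds. A frame is given by
\[
(z_1,\dots,z_4)=\big(\xi,\ \xi(\xi-1),\ \xi^2(\xi-1),\ \xi^2(\xi-1)^2\big),\qquad\alpha_i=\tfrac i5,\qquad(\beta_1,\dots,\beta_4)=\big(0,\tfrac13,\tfrac12,\tfrac23\big).
\]
As before, $\{4\}$ is a drop and $V_1=0$. We have $V_4=0122$. The seven generators of $P_5$ are
\[
1111=U_1,\quad1122=U_2,\quad1223=U_3,\quad1234=U_4,\quad1222=U_3-\nu,\quad1233=U_4-\nu,
\]
and $1112$. Every nonnegative combination of the first six recipes satisfies (A). We also have
\[
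1112+1222=1111+1223,\qquad1112+1233=1111+1234.
\]
So every other point of $P_5$ has the form $x_0\cdot1112+\sum_{r=1}^4x_rU_r$ with all $x_r\ge0$. Put $m=\sum_{r=1}^4 rx_r$.

If $x_0\le m$, use the recipe $1112=U_5-V_4$. Then $n=5x_0+m$ and $\ell_1\ge x_0+m$, so (A) holds. If $x_0\ge m$, use $1112=U_4-V_4$. Then $n=4x_0+m\le5x_0$ and $\ell_4\ge2x_0$, so (B) holds with $k=4$. This proves Theorem~\ref{thm:main} for $d=5$.

\subsection{A sextic cover of genus one}
Let $C$ be the smooth model of the curve $f=0$, where
\[
f(\xi,t)=\sum_{j=0}^6c_j(t)\xi^{6-j}=(45-40t)\xi^6+24t\xi^5+45t\xi^4+40t^2\xi^3+15t^2\xi^2-t^3 .
\]

\begin{lemma}\label{lem:genus1}
The cover $t\colon C\to\PP^1$ is geometrically irreducible. Its branch points are $0,\infty,1,-\frac18$, with cycle types $(2,2,2)$, $(3,3)$, $(5,1)$, $(2,1,1,1,1)$, and it satisfies \eqref{eq:gen}. It has a frame with $\alpha_i=1+i/3$ and $\beta_i=i/2$ for $1\le i\le5$. For this frame, $\{1\}$ is a drop at $-\frac18$, and $\{1,2\}$ is a drop at $1$.
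\end{lemma}

\begin{proof}
The monomial change of coordinates $u=\xi^2/t$, $v=\xi^3/t$ is invertible, and gives
\[
f/t^3=45u^3+45u^2+15u-1+24uv+40v-40v^2 .
\]
The polynomials $45u^3+45u^2+15u-1=\frac13(5(3u+1)^3-8)$ and $-40v^2+40v-1$ have distinct nonzero roots. By Newton polygons, the cycle type at $0$ is $(2,2,2)$, with $|\xi|\asymp|t|^{1/2}$, and the cycle type at $\infty$ is $(3,3)$, with $|\xi|\asymp|t|^{1/3}$. Next,
\[
f(\xi,1)=(\xi+1)^5(5\xi-1),\qquad\partial_tf(-1,1)=-72,
\]
so the cycle type at $1$ is $(5,1)$. A group containing elements of types $(3,3)$ and $(5,1)$ is doubly transitive. In particular, $C$ is geometrically irreducible.

These three fibers contribute $11$ to the total ramification $10+2g$. As $C$ is birational to a plane cubic, $g\le1$. So $g=1$, the cubic is smooth, and there is exactly one more ramification point, which is simple. It is $(\xi,t)=(-\frac14,-\frac18)$, where $f=\partial_\xi f=0$. This gives the last cycle type, and \eqref{eq:gen} follows.

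We take the basis of Birch and Merriman \cite{BM}:
\[
z_i=\sum_{j<i}c_j\xi^{i-j}=-\sum_{j\ge i}c_j\xi^{i-j}\qquad(1\le i\le5).
\]
The two expressions show that $z_i$ is regular where $t\ne0,\infty$. The exponents of $t$ in $c_j$ lie between $j/2$ and $1+j/3$, which gives (F1). Condition (F2) is clear, and both sides of (F3) equal $5$.

Let $\tau\in\{1,-\frac18\}$. Then $c_0(\tau)\ne0$, so $\xi$ is regular above $\tau$. In $\QQ[\xi,t,y]$ we have
\[
h(y):=\sum_{i=1}^5y^{5-i}z_i+\sum_{i=0}^5c_i(\tau)y^{5-i}\equiv\frac{f(\xi,\tau)-f(y,\tau)}{\xi-y}\pmod{t-\tau}.
\]
For $\tau=-\frac18$, the function $h(-\frac14)$ vanishes at every point above $\tau$, and its coefficient of $z_1$ is nonzero. So $\{1\}$ is a drop.

For $\tau=1$, the functions $h(-1)$ and $h'(-1)$ are congruent to $(\xi+1)^4(5\xi-1)$ and $(\xi+1)^3(5\xi-1)$. Both are therefore $O(|t-1|^{3/5})$. Their coefficients of $(z_1,z_2)$ are $(1,-1)$ and $(-4,3)$, which are independent. Since $2\ind\sigma_1-\ind\sigma_1^2=4$, the set $\{1,2\}$ is a drop.
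\end{proof}

We mark the vectors attached to this frame with primes:
\[
U_1'=22233,\quad U_2'=34456,\quad U_3'=45678,\qquad V_1'=01122,\quad V_2'=12345 .
\]

\subsection{Degree six}
For the sextic trinomial we have
\begin{gather*}
U_1=11111,\quad U_2=11122,\quad U_3=11223,\quad U_4=12234,\quad U_6=12345,\\
V_2=00011,\quad V_4=00123,\quad V_5=01234 .
\end{gather*}
Lemma~\ref{lem:gens} gives thirteen generators of $P_6$. They are these five vectors $U_r$, the vector $11112$, and
\begin{gather*}
11222=U_3-\nu,\quad12233=U_4-\nu,\quad12344=U_6-\nu,\quad12223=U_4-V_2,\\
12334=U_6-V_2,\quad12333=U_6-V_2-\nu,\quad12222=U_6-V_4 .
\end{gather*}
For these seven recipes, $(n,\ell_1)$ is $(3,1)$, $(4,2)$, $(6,4)$, $(4,2)$, $(6,4)$, $(6,2)$, $(6,2)$ respectively, and $\ell_1=a_1-2c$. So (A) holds for every combination of the twelve generators other than $11112$.

Now write an arbitrary $\be\in P_6$ as a nonnegative combination of the generators. We apply the following relations from left to right, in the order listed, each as far as the coefficients allow:
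\begin{align*}
11112+\mathbf v&=11111+(\mathbf v+\nu)\qquad(\mathbf v=11222,\ 12222,\ 12233,\ 12333,\ 12344),\\
11112+12334&=11223+12223,\\
11112+12345&=11223+12234,\\
11122+12223&=11111+12234 .
\end{align*}
If $11112$ disappears, we are done. Otherwise
\[
\be=x_1\cdot11111+x_2\cdot11112+x_3\cdot11223+x_4\cdot12234+x_5\cdot\mathbf w,\qquad x_i\ge0,
\]
where $\mathbf w=11122$ (Case I) or $\mathbf w=12223$ (Case II). Note that $\sum x_i=e_1$.

We realize $\be$ in the order $(e_5,e_4,e_3,e_2,e_1)$ in Case I, and in the order $(e_5,e_3,e_4,e_1,e_2)$ in Case II. The table gives recipes for the reordered generators on both covers.
\[
\begin{array}{c|c|l|c|l|c}
\text{coefficient}&\text{vector}&\text{trinomial}&(n,\ell_1)&\text{genus one}&(n,\ell_1,\ell_2)\\ \hline
x_1&11111&U_1&(1,2)&U_1'-V_1'-\one_{\{1\}}&(1,0,-2)\\
&&&&U_2'-V_2'-\one_{\{1,2\}}&(2,-2,0)\\
x_2&21111&U_2+U_3-V_5&(5,0)&U_1'-V_1'&(1,2,0)\\
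x_3&32211&2U_1+U_3-V_5&(5,2)&U_3'-V_1'-V_2'&(3,1,1)\\ \hline
x_4\ \text{(I)}&43221&3U_1+U_2-V_5&(5,3)&U_1'+U_3'-2V_2'&(4,1,2)\\
x_5\ \text{(I)}&22111&U_1+U_4-V_5&(5,1)&U_2'-V_2'&(2,0,2)\\ \hline
x_4\ \text{(II)}&42312&U_1+3U_3-2V_5&(10,1)&U_3'-3V_1'&(3,3,0)\\
x_5\ \text{(II)}&32212&2U_3+U_4-2V_5&(10,0)&U_2'-2V_1'&(2,2,0)
\end{array}
\]
Summing with the coefficients $x_i$, we get three recipes for $\be$. Recipe $0$ uses the trinomial and has $c=0$. Recipes $1$ and $2$ use the genus one cover, with the drops $\{1\}$ and $\{1,2\}$ respectively. Both have $c=x_1$ and $n\le4e_1$. We use recipe $2$ only in Case I, so the coordinates in the drop are always the largest ones.

Let $s_0$ and $s_1$ be the values of $3\ell_1-n$ for recipes $0$ and $1$, and let $s_2$ be the value of $3\ell_2-n$ for recipe $2$. If $s_0\ge0$, then recipe $0$ satisfies (A). So assume that $s_0<0$.

In Case I,
\[
s_0=5x_1-5x_2+x_3+4x_4-2x_5,\quad s_1=-x_1+5x_2-x_4-2x_5,\quad s_2=-2x_1-x_2+2x_4+4x_5,
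\]
and therefore
\[
3s_0+4s_1+4s_2=3x_1+x_2+3x_3+16x_4+2x_5\ge e_1 .
\]
In Case II,
\[
s_0=5x_1-5x_2+x_3-7x_4-10x_5,\qquad s_1=-x_1+5x_2+6x_4+4x_5,
\]
and therefore
\[
s_0+3s_1=2x_1+10x_2+x_3+11x_4+2x_5\ge e_1 .
\]
Thus $s_k\ge e_1/8\ge n/32$ for some $k\in\{1,2\}$, with $k=1$ in Case II. For recipe $k$, this says that $n\le\frac{96}{33}\ell_k\le2.99\,\ell_k$.

It remains to check that $2c\le n$. This is clear for recipe $2$. For recipe $1$, the inequality $s_0<0$ gives $x_1\le x_2+x_5$ in Case I, and $x_1\le x_2+2x_4+2x_5$ in Case II. In both cases the table shows that $x_1\le n-x_1$. So recipe $k$ satisfies (B), and the proof of Theorem~\ref{thm:main} is complete. \qed

\section{Kummer extensions and the proof of Theorem~\ref{thm:all}}\label{sec:imprim}

By Section~\ref{sec:nec}, it remains to construct fields. Whenever we prescribe the logarithms of some primes, we mean that the primes are distinct, exceed a large constant $H$, and have those logarithms up to $O(1)$. This is possible whenever the prescribed values are nonnegative.

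For $d=4$, take primes $p,q,r$ with logarithms $e_1+e_2-e_3$, $e_1+e_3-e_2$ and $e_2+e_3-e_1$. Lemma~\ref{lem:crit} applies to the elements $\sqrt{pq},\sqrt{pr},\sqrt{qr}$ of $\QQ(\sqrt{pq},\sqrt{pr})$.

For $d=6$, Theorem~\ref{thm:main} lets us assume that $\be\notin P_6$. This assumption leaves enough room for a simple sieve.

\begin{lemma}\label{lem:sqfree}
Let $E$ be a field of degree $r\le3$, and let $\mf c$ be a fractional ideal. Let $\mf f$ be a product of at most three prime ideals, each of norm at least $H$. Suppose that $H$ is sufficiently large and that $N=R^r/\Nm\mf c\ge H\Delta_E^{3/2}$. Then there is $\gamma\in\mf c$, all of whose conjugates have absolute value in $[R/2,R]$, such that $\mf g=\gamma\mf c^{-1}$ is prime to $\mf f$ and is squarefree up to a factor of absolutely bounded norm.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_E$ and $L=N/\sqrt\Delta$. The first minimum of a fractional ideal $\mf b$ is at least $(\Nm\mf b)^{1/r}$. Applying this to the trace dual and using transference, the last minimum is $O((\Delta\Nm\mf b)^{1/r})$. Since $N\ge H\Delta$, there are $\gg L$ elements of $\mf c$ with conjugates of the required size.

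Let $\mf q$ be an integral ideal of norm $q$. The bound on the last minimum shows that $\mf{cq}$ has $O(L/q+\sqrt\Delta)$ elements of length at most $R$. The bound on the first minimum shows that $O(N/q)$ of them are nonzero. So the number of nonzero ones is
\[
\ll L/q+\min(\sqrt\Delta,N/q).
\]
Sum this over the prime factors $\mf q$ of $\mf f$, and over all even powers $\mf q$ of prime ideals with $q>q_0$. Each integer is the norm of at most three prime powers, so the sum is
\[
\ll \frac LH+\sqrt\Delta+\frac L{\sqrt{q_0}}+\sum_{m\ge1}\min\Big(\sqrt\Delta,\frac N{m^2}\Big)\ll\frac LH+\frac L{\sqrt{q_0}}+N^{1/2}\Delta^{1/4}\ll\frac L{\sqrt{q_0}}+\frac L{\sqrt H}.
\]
Now take $q_0$ and $H$ large.
\end{proof}

Note that $\Nm\mf g\asymp N$. For large $H$, some prime therefore divides $\mf g$ exactly once, and the radical extensions below have the expected degrees.

\subsection{Quadratic extensions of cubic fields}
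Let $\be\in D_3\setminus P_6$. Choose primes $q_0,q_1,q_2$ with
\[
\log q_0=\max(0,\delta_4-\delta_2),\qquad\log q_1=\max(0,\delta_5-\delta_2),\qquad\log(q_0q_1q_2)=\delta_1-\delta_2 .
\]
The prescribed value of $\log q_2$ is nonnegative, because the inequalities of $D_3$ say that $\delta_2,\delta_4,\delta_5\le\delta_1$ and $\delta_4+\delta_5\le\delta_1+\delta_2$. Choose primes $p_0,p_1,p_2$ with $\log(p_i/q_i)$ equal to $\delta_2-\delta_4$, $\delta_2-\delta_5$ and $\delta_2+\delta_4+\delta_5$ respectively.

Put $P=p_0p_1p_2$, $Q=q_0q_1q_2$, $\theta=\sqrt[3]{P/Q}$ and $E=\QQ(\theta)$. The elements $1,Q\theta,P/\theta$ span an order of index at most $3$ in $\cO_E$. Up to $O(1)$, their logarithmic lengths are $0,e_1,e_2$, and $\log\Delta_E=2(e_1+e_2)$.

Put $\mu_0=1$ and $\mu_{i+1}=\mu_i\theta q_i/p_i$, so that $\mu_3=\mu_0$. The lattice spanned by $\mu_0,\mu_1,\mu_2$ is stable under $Q\theta$ and $P/\theta$. It therefore has bounded index in the fractional ideal $\mf a$ that it generates. The $\mu_i$ are orthogonal, with logarithmic lengths $0$, $\delta_4$, $\delta_4+\delta_5$ up to $O(1)$.

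Apply Lemma~\ref{lem:sqfree} with $\mf c=\mf a^{-2}$, $\mf f=\cO_E$, and $R$ a large constant times $\exp(2e_3)$. Then
\[
\log N=2(e_3+e_4+e_5)-2(e_1+e_2)+O(1).
\]
Since $\be\notin P_6$, either $e_3>e_1+e_2$ or $e_4>2e_2$. In both cases $2(e_3+e_4+e_5)\ge5(e_1+e_2)$, so the hypothesis of the lemma holds.

Let $K=E(\sqrt\gamma)$. The five elements $Q\theta$, $P/\theta$, $\mu_i\sqrt\gamma$ are integral, with logarithmic lengths $e_1,\dots,e_5$ up to $O(1)$. Also $\Delta_K\gg\Delta_E^2N\gg\exp(2\sum e_i)$. By Lemma~\ref{lem:crit}, $\be(K)=\be+O(1)$.

\subsection{Cubic extensions of quadratic fields}
Let $\be\in D_2\setminus D_3$. Choose primes $p\equiv3\pmod4$ and $q,r,r',s$ with
\begin{gather*}
\log p=\min\big(e_1-\delta_3,\tfrac12(e_1-\delta_5)\big),\qquad\log(pr)=e_1-\delta_3,\qquad\log(p^2s)=e_1-\delta_5,\\
\log(rr's)=2e_1,\qquad\log(q^2s)=2e_2+2e_3-e_1-e_4-e_5 .
\end{gather*}
The prescribed logarithms of $p,r,r',s$ are nonnegative, since $\delta_3,\delta_5\le e_1$. For $q$, note that $\log s=\max(0,2\delta_3-\delta_5-e_1)$. So $\log q\ge0$ follows from the last two inequalities of $D_2$.

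Let $E=\QQ(\sqrt{\pm rr's})$, with the sign chosen so that $p$ splits. Let $\mf p,\mf r,\mf s$ be primes above $p,r,s$, and put
\[
\mf a=\mf{pr},\qquad\mf f=q\mf s,\qquad\mf a'=\mf a^2\mf f^{-1}=\frac r{qs}\,\mf p^2\mf s .
\]
A primitive ideal of norm $m\ll\sqrt{\Delta_E}$ has a basis of lengths $m$ and $O(\sqrt{\Delta_E})$. This applies to $\mf{pr}$ and to $\mf p^2\mf s$.

Apply Lemma~\ref{lem:sqfree} with $\mf c=\mf a^{-3}\mf f^2$ and $R$ a large constant times $\exp(3e_3-3e_1)$. Then
\[
\log N=2e_4+2e_5-e_1-e_2-e_3+O(1).
\]
Since $\be\notin D_3$, either $e_2>2e_1$ or $e_4>e_1+e_3$. In both cases the main term is at least $3e_1$, so the hypothesis of the lemma holds.

Let $K=E(\gamma^{1/3})$. We have $\gamma\mf a^3=\mf f^2\mf g$ and $\gamma^2\mf a'^3=\mf f\mf g^2$, so
\[
\cO_E\oplus\mf a\gamma^{1/3}\oplus\mf a'\gamma^{2/3}\subseteq\cO_K .
\]
Our choices give $\log(r/(qs))=e_1-2e_3+e_5+O(1)$. So the three summands have bases with logarithmic lengths at most $(0,e_1)$, $(e_2,e_3)$ and $(e_4,e_5)$, up to $O(1)$. Every prime dividing $\mf{fg}$ exactly once is totally ramified in $K/E$, whence
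\[
\Delta_K\gg\Delta_E^3\Nm(\mf{fg})^2\gg\exp\big(2\textstyle\sum e_i\big).
\]
By Lemma~\ref{lem:crit}, $\be(K)=\be+O(1)$. This completes the proof of Theorem~\ref{thm:all}. \qed

\section{Discussion}

\subsection{Density functions}
Vakil and Vemulapalli conjecture that the exponent counting number fields with given normalized minima equals the normalized dimension of the corresponding locus in the Hurwitz space \cite[Section~8]{VV}. For $d=5$, the geometric function is computed in \cite[Section~7.2]{FV1}, and its support is $\mathcal P_5$. Theorem~\ref{thm:main} gives $\gg X^{1/40}$ fields of discriminant $\asymp X$ near each point of $\mathcal P_d$, for $d\le6$. So in degree $5$ the number of fields grows like a power of $X$ at exactly the predicted points. We do not prove that the exponent is the predicted one. Our fields are fibers of fixed covers, and we do not expect them to be numerous enough for that.

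\subsection{Higher degree}
Theorem~\ref{thm:spec} holds in every degree. The restriction $d\le6$ in Theorem~\ref{thm:main} enters only in Section~\ref{sec:deduce}, where we exhibit enough covers and recipes to fill $P_d$. For $d\ge7$ we make no claim that all of $P_d$ is realized.

\begin{thebibliography}{BGP}

\bibitem[Be]{Be} S.~Beckmann, \emph{On extensions of number fields obtained by specializing branched coverings}, J. Reine Angew. Math. \textbf{419} (1991), 27--53.

\bibitem[BM]{BM} B.~J.~Birch and J.~R.~Merriman, \emph{Finiteness theorems for binary forms with given discriminant}, Proc. London Math. Soc. (3) \textbf{24} (1972), 385--394.

\bibitem[BGP]{BGP} E.~Bombieri, A.~Granville and J.~Pintz, \emph{Squares in arithmetic progressions}, Duke Math. J. \textbf{66} (1992), 369--385.

\bibitem[Da]{Da} H.~Davenport, \emph{On some infinite series involving arithmetical functions}, I and II, Quart. J. Math. Oxford \textbf{8} (1937), 8--13 and 313--320.

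\bibitem[FV1]{FV1} S.~Frengley and S.~Vemulapalli, \emph{Tschirnhausen bundles of quintic covers of $\PP^1$}, arXiv:2507.06942.

\bibitem[FV2]{FV2} S.~Frengley and S.~Vemulapalli, \emph{Tschirnhausen bundles of sextic covers of $\PP^1$}, arXiv:2604.04709.

\bibitem[Gr]{Gr} G.~Greaves, \emph{Power-free values of binary forms}, Quart. J. Math. Oxford (2) \textbf{43} (1992), 45--65.

\bibitem[Le]{Le} F.~Legrand, \emph{Specialization results and ramification conditions}, Israel J. Math. \textbf{214} (2016), 621--650.

\bibitem[Pr]{Pr} K.~Prachar, \emph{\"Uber die kleinste quadratfreie Zahl einer arithmetischen Reihe}, Monatsh. Math. \textbf{62} (1958), 173--176.

\bibitem[VV]{VV} R.~Vakil and S.~Vemulapalli, \emph{Tschirnhausen bundles of covers of the projective line}, arXiv:2410.22531.

\bibitem[V1]{V1} S.~Vemulapalli, \emph{Bounds on successive minima of orders in number fields and scrollar invariants of curves}, arXiv:2207.10522.

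\bibitem[V2]{V2} S.~Vemulapalli, \emph{The successive minima of lattices arising from orders in low degree number fields}, arXiv:2404.18985.

\end{thebibliography}

\end{document}
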